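\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}
\newtheorem{lemm}[theo]{Lemma}
\renewcommand{\thesection}{\Roman{section}}
\numberwithin{equation}{section}
\def\la{\langle}
\def\ra{\rangle}
\def\Tr{\mathop{\rm Tr}\nolimits}
\def\bS{{\mathbf S}}
\def\bs{{\boldsymbol\sigma}}
\def\bm{{\mathbf m}}
\def\bj{{\mathbf j}}
\def\bn{{\mathbf n}}
\def\bX{{\mathbf X}}
\def\tO{\tilde O}
\def\mybox{\hfill$\Box$}
\begin{document}

\begin{center}
{\Large\bf Jacobson generators and the low-temperature laws\\[1mm]
of the ferromagnetic Heisenberg chain}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove, for every spin $S$, three low-temperature laws for the quantum
ferromagnetic Heisenberg chain that were predicted by Takahashi and his
collaborators. The free energy in zero field is
$-\zeta(3/2)(4\pi S)^{-1/2}T^{3/2}+T^2/(4S^2)+O(T^{2+c})$ with $c>0$; the
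second term is absent for free magnons. The susceptibility is asymptotic to
$2S^4/(3T^2)$. The magnetization in a field $h$ becomes a function of
$S^3h/T^2$, determined by a quantum rotor. We also show that the spin
correlations converge to those of Brownian motion on the sphere. The spins are
treated as Fock modules, whose Jacobson generators create and annihilate
magnons. The Dyson realization of these generators factorizes the magnon
current, and this leads to the $T^2$ term.
\end{abstract}

\section{Introduction}

Since the work of Bloch~\cite{Bloch} and Dyson~\cite{Dyson}, a cold
ferromagnet has been described as a dilute gas of magnons above an ordered
state. In one dimension there is no order at positive temperature, and this
description is only partly correct. The present paper is concerned with the
first effects that it misses. We consider the spin $S$ chain
\begin{equation}
H=\sum_{x=1}^{L-1}(S^2-\bS_x\cdot\bS_{x+1})+h\sum_{x=1}^L(S-S^3_x),
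\qquad h\ge0,
\end{equation}
and its free energy $f(T,h)=-\lim_{L\to\infty}TL^{-1}\log\Tr e^{-H/T}$.

Takahashi~\cite{Tak} predicted in 1986 that the free energy and the zero-field
susceptibility satisfy
\begin{equation}
f(T,0)=-\frac{\zeta(3/2)}{\sqrt{4\pi S}}\,T^{3/2}+\frac{T^2}{4S^2}+\cdots,
\qquad \chi(T)=\frac{2S^4}{3T^2}+\cdots. \label{pred}
\end{equation}
His modified spin-wave theory imposes zero magnetization through a chemical
potential. It is an uncontrolled approximation, but for $S=1/2$ it agrees with
numerical solutions of the Bethe ansatz equations~\cite{TY}. The formula for
$\chi$ is that of Fisher's classical chain~\cite{Fisher}. It was later
argued~\cite{NT,TNS} that the whole magnetization curve is classical on the
scale $h\sim T^2$.

The rigorous theory of the free energy began with bounds of Conlon and
Solovej~\cite{CS} and of T\'oth~\cite{Toth}. The leading term was established
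by Correggi, Giuliani and Seiringer~\cite{CGS} in three dimensions, by
Napi\'orkowski and Seiringer~\cite{NS} in one dimension, and by
Klippel~\cite{Klippel} in two. Benedikter~\cite{Ben} obtained an upper bound
with an interaction term for large spin in two and three dimensions. Recent
preprints~\cite{OAI} treat magnetic order in dimension three and higher. For
the chain, the best result known to us is that of~\cite{NS}, which gives the
first term of $f$ in~(\ref{pred}). It is noted there that the predicted second
term disagrees with ordinary spin-wave theory. Here we prove both formulas
in~(\ref{pred}), and the scaling law for the magnetization, for every $S$.

Our terminology follows the treatment of Fock representations by Palev,
Stoilova and Van der Jeugt~\cite{PSV}. They use the Jacobson generators of a
(super)algebra as creation and annihilation operators. Triple relations take
the place of the canonical relations, and the Dyson realization connects the
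generators with oscillators. A spin $S$ is the simplest of their modules, of
order $p=2S$. Working directly with the generators has two advantages. There
are no unphysical states, so the Lee--Yang theorem applies and gives a
substitute for Wick's theorem. Moreover, in the Dyson realization the
nonlinear part of the magnon current has a lattice gradient as a factor.

To use these facts in a disordered chain, we polarize the spins to the left of
a movable wall. The free energy is the work needed to move the wall. It
depends only on the magnon density at the wall, where the gas is dilute. Away
from the wall the density of free magnons grows linearly, and the $T^2$ term
turns out to be Dyson's interaction energy of this density gradient.

In section~II we introduce the generators and prove the Wick bound
(Theorem~\ref{wick}). Section~III contains an estimate for the energy in an
interval, uniform in the length of the chain (Theorem~\ref{local}). The
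expansion of $f(T,0)$ is Theorem~\ref{free} in section~IV, where the proof is
split into four lemmas. Section~V gives the magnetization, the correlation
functions and the susceptibility (Theorem~\ref{scaling}).

We use the following notation. The spin $S$ is fixed, $T$ is small, and
\begin{equation}
g=1/S,\qquad \beta=S/T,\qquad \theta=\beta^{-1/2}.
\end{equation}
The chain is a finite interval $\Lambda\subset\mathbb Z$. For a bond
$e=(x,x+1)$ we put $\nabla_e\varphi=\varphi(x)-\varphi(x+1)$ and
$d_e=\delta_x-\delta_{x+1}$. The Laplacian $\Delta$ has free ends, so that
$(\varphi,-\Delta\varphi')=\sum_e\nabla_e\varphi\nabla_e\varphi'$ and
$\|\nabla\varphi\|_\infty\le\|\Delta\varphi\|_1$. Positive constants $C,c$ may
depend on $S$, but not on $T$ or $\Lambda$.

\section{Jacobson generators and a Wick bound}

The Fock module $W_p$ of~\cite{PSV}, taken for $sl(2)$ with $q=1$ and $p=2S$,
is the spin $S$ representation. Its Jacobson generators are $a^\pm=S^\mp$. Put
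$b=a^-/\sqrt p$ and $n=S-S^3$. Then
\begin{equation}
[b,b^\dagger]=1-gn,\qquad [[b,b^\dagger],b]=gb. \label{triple}
\end{equation}
The Dyson realization is $a^+=c^+$, $a^-=(p-n)c^-$, with Bose operators
$c^\pm$. Accordingly we define $a=(1-n/p)^{-1}b$, which corresponds to
$\sqrt p\,c^-$. This operator is well defined since $n<p$ on the range of $b$,
and
\[
n=b^\dagger a=a^\dagger b=b^\dagger b+\tfrac g2\,n(n-1).
\]

For $x\ne y$ let
\[
k_{xy}=g(S^2-\bS_x\cdot\bS_y)
=n_x+n_y-b_x^\dagger b_y-b_y^\dagger b_x-gn_xn_y .
\]
For a potential $V\ge0$ we consider $K=\sum_ek_e+\sum_xV(x)n_x$. Thus
$\beta K=H/T$ if $V=h/S$. We write $Z=\Tr e^{-\beta K}$, $\la\cdot\ra$ for the
Gibbs state, and $X(t)=e^{tK}Xe^{-tK}$. In every correlation function the
times decrease weakly from left to right and span at most $\beta$. By
H\"older's inequality such a function is bounded by the product of the norms
of its factors. Also $\la X(t)Y\ra=\la Y(\beta-t)X\ra$.

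Let $\Omega=-\Delta+V$, $P_t=e^{-t\Omega}$ and
$b(\varphi)=\sum_x\varphi(x)b_x$. From~(\ref{triple}) one finds
$[b(\varphi),K]=b(\Omega\varphi)+gJ(\varphi)$, where
$J(\varphi)=\sum_e(\nabla_e\varphi)J_e$ and, for $e=(x,y)$,
\begin{equation}
J_e=n_xb_y-n_yb_x=(\nabla_ea^\dagger)\,\pi_e,\qquad \pi_e=b_xb_y.
\label{current}
\end{equation}
Integrating this equation of motion gives
\begin{equation}
b(\varphi)(t)=b(P_R\varphi)(t-R)-g\int_0^RJ(P_r\varphi)(t-r)\,dr .
\label{duh}
\end{equation}
The adjoint formula moves $b^\dagger$ forward in time.

The matrices of $e^{-tK}$, $b$ and $b^\dagger$ in the occupation basis are
nonnegative. Hence a correlation function can be estimated by dominating its
factors entry by entry. Up to constants, $a$ is dominated by $b$, $a-b$ by
$b^\dagger b^2$, $n$ by $b^\dagger b$, and $n(n-1)$ by $(b^\dagger)^2b^2$.

We shall also view a spin as the symmetric subspace of $p$ qubits. Then
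$\sqrt p\,b_x$ is the sum of the annihilation operators of the qubits at $x$.
Furthermore $k_{xy}=\frac g2\sum(1-\tau)$, where $\tau$ runs over the
transpositions of a qubit at $x$ with a qubit at $y$. Correlation functions of
qubit operators are defined by placing the symmetrizing projection first in
the trace. The next lemma is a form of the Lee--Yang theorem of
Asano~\cite{Asano} and of Suzuki and Fisher~\cite{SF}; see also~\cite{OAI}. We
recall the argument.

\begin{lemm}\label{LY}
(i) For $B\subset\Lambda$, $\la\prod_{x\in B}w_x^{n_x}\ra\ne0$ if all
$|w_x|<1$.\\
(ii) If each $A_i$ creates or annihilates a particle on one qubit, then
$\la\prod_i(1+s_iA_i(t_i))\ra\ne0$ if all ${\rm Re}\,s_i>0$.
\end{lemm}

\noindent{\bf Proof.}
The symmetrizing projection is the limit of $\exp(-t\sum(1-\tau))$ as
$t\to\infty$, with transpositions inside the sites. So by Trotter's formula the
operator under the trace is a limit of products of factors
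$1-\lambda+\lambda\tau$, with $0<\lambda<1$, and of one-qubit matrices. Let
$\mathcal D$ be the unit disc in case~(i) and the right half-plane in
case~(ii). Each one-qubit matrix sends a vector $(1,w)$ with $w\in\mathcal D$
to a nonzero multiple of another such vector. A common change of basis leaves
the transpositions unchanged, so we may take $\mathcal D$ to be the unit disc.

Define the symbol of a factor $Y$ as the bilinear pairing of
$\bigotimes(1,u_i)$ with $Y\bigotimes(1,w_i)$. It has no zero in the unit
polydisc. This is clear for a one-qubit factor. For $1-\lambda+\lambda\tau$, a
zero would give two values of $w\mapsto(1+u_1w)/(1+u_2w)$ with negative ratio.
That is impossible, because the image of $\mathcal D$ is convex and does not
contain $0$.

Insert ${\rm diag}(1,r)$, with $0<r<1$, on every qubit after each factor. The
trace is obtained from the product of the symbols by repeated contractions
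$\alpha_0+\alpha_1u+\alpha_2w+\alpha_3uw\mapsto\alpha_0+r\alpha_3$. If the
left side has no zero in the bidisc, then $\alpha_0\ne0$, and setting $u=w$
shows that $|\alpha_3|\le|\alpha_0|$. So contractions create no zeros, and the
trace is nonzero. By Hurwitz's theorem the limiting function has no zeros or
vanishes identically. In both cases it is positive at the origin. \mybox

\begin{theo}\label{wick}
Let $k$ of the operators $A_1,\dots,A_{2k}$ be of the form $b_x^\dagger(t)$
and the others of the form $b_x(t)$. Then
\[
0\le\la A_1\cdots A_{2k}\ra\le k^k\sum\ \prod_{(i<j)}\la A_iA_j\ra,
\]
where the sum is over the pairings of creation with annihilation operators.
\end{theo}

\noindent{\bf Proof.}
Both sides are multilinear, so it suffices to treat qubit operators. For
$s_i>0$ the polynomial $\la\prod(1+\lambda s_iA_i)\ra$ is even in $\lambda$. By
Lemma~\ref{LY} its zeros are imaginary, so it equals
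$\prod_{j=1}^k(1+c_j\lambda^2)$ with $c_j\ge0$. The inequality of the
arithmetic and geometric means gives
\[
\la A_1\cdots A_{2k}\ra\prod_is_i\le
\Bigl(\frac1k\sum_{i<j}s_is_j\la A_iA_j\ra\Bigr)^k .
\]
Only the $k^2$ pairs of a creation and an annihilation operator contribute.
For these choose numbers $\gamma_{ij}>\la A_iA_j\ra$. Duality for the
assignment problem with weights $\log\gamma_{ij}$ provides $s_i>0$ such that
$s_is_j\gamma_{ij}\le1$, with equality along one pairing. Hence
$\la A_1\cdots A_{2k}\ra\le k^k\prod\gamma_{ij}$ along that pairing. Now let
$\gamma_{ij}$ decrease to $\la A_iA_j\ra$. \mybox

\section{Local energy bounds}

For an interval $W\subset\Lambda$, let $K_W$ be the sum of the terms of $K$
supported in $W$.

\begin{theo}\label{local}
Let $V'\ge0$ agree with $V$ on $W$ and be constant on each component of
$\Lambda\setminus W$. Then
\[
\beta\la K_W\ra\le C(1+\theta|W|)\log^3\beta+C\beta\|V-V'\|_1 .
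\]
\end{theo}

The proof uses two lemmas and three standard facts. Removing a bond increases
the partition function. Compressing $K$ to a subspace decreases it. Finally,
$Ze^{\beta\la X\ra}\le\Tr e^{-\beta(K-X)}$ by the Peierls--Bogoliubov
inequality. The first lemma is essentially contained in~\cite{CGS}.

\begin{lemm}\label{gap}
Let $B$ be an interval and $\Sigma_B$ its total spin quantum number. For
$x\ne y$ in $B$,
\[
k_{xy}\le C|x-y|K_B,\quad S|B|-\Sigma_B\le C|B|^2K_B,\quad
\log\Tr_Be^{-\beta K_B/2}\le C(1+\theta|B|)\log^2\beta .
\]
\end{lemm}

\noindent{\bf Proof.}
A transposition of qubits at $x$ and $y$ is a product of transpositions
$\tau_i$ across the intervening bonds, each bond occurring at most twice. The
first bound follows from
$\|(1-\prod\tau_i)\psi\|\le\sum\|(1-\tau_i)\psi\|$. The second follows from
$\sum_{x\ne y}Sk_{xy}=(S|B|-\Sigma_B)(S|B|+\Sigma_B+1)$. There are at most
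$(p|B|+1)|B|^j$ states with $\Sigma_B=S|B|-j$. So the trace is at most $C|B|$
when $|B|\le\sqrt\beta/\log\beta$. A longer interval is cut into pieces of
this size. \mybox

\begin{lemm}\label{freeze}
Let $V\ge0$ be constant. Let $Z(L)$ be the partition function of $L$ sites,
and $Z'(L)$ that of the compression $K'$ of $K$ to the states with $n=0$ at the
first site. Then $Z(L)\le Z'(L)\exp(C\log^3\beta)$, uniformly in $V$ and $L$.
\end{lemm}

\noindent{\bf Proof.}
Compressing at the second site as well shows that $Z'(L)$ is nondecreasing. It
therefore suffices to treat those $L$ for which $Z(L)\ge Z(L')$ for all
$L'\le L$. Put $\ell=\lfloor\epsilon\sqrt\beta/\log\beta\rfloor$, with a small
constant $\epsilon$. If $L\le\ell+1$, use Lemma~\ref{gap} and $Z'\ge1$.
Otherwise let $B=\{0,\dots,\ell\}$ consist of the first sites. Then
\[
Z(L)\,e^{\beta\la K_B\ra/2}\le Z(L-\ell-1)\Tr_Be^{-\beta K_B/2},
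\]
so $\beta\la K_B\ra\le C\log^2\beta$. For small $\epsilon$, Lemma~\ref{gap}
shows that $\Sigma_B=S|B|$ with probability at least $1/2$.

The projection onto $\Sigma_B=S|B|$ is $p|B|+1$ times the average over
directions $\bn$ of the projection onto the product state
$|\bn\ra^{\otimes p|B|}$. The expectation of the latter is largest for the
empty state. Indeed, by Trotter's formula the Gibbs operator is a limit of
positive combinations of permutations times
$\bigotimes{\rm diag}(1,z_i)$, with $0<z_i\le1$. Each trace factorizes over
the cycles of the permutation, as in~\cite{Toth}. A cycle meeting $B$
contributes a product of numbers $\la\bn|{\rm diag}(1,z)|\bn\ra\in[0,1]$, and
these equal $1$ for the empty state. Hence $B$ is empty with probability at
least $c/\ell$.

Let $z_x=\sin(\pi x/2\ell)$ on $B$ and $z_x=1$ elsewhere. Put
\[
F(n)=\prod_xz_x^{n_x},\qquad
U(s)=\Bigl\la\prod_x\bigl(z_x^2+s(1-z_x^2)\bigr)^{n_x}\Bigr\ra .
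\]
Then $U(0)=\la F^2\ra\ge c/\ell$. By Lemma~\ref{LY}, $0<|U(s)|\le1$ for
$|s|<1$. Carath\'eodory's inequality for $-\log U$ gives
$U'(0)\le2U(0)\log(1/U(0))\le CU(0)\log\beta$.

We have $FKF=\frac12(F^2K+KF^2)+Y$, where $Y$ has matrix elements
$-\frac12(F(n)-F(n'))^2K_{nn'}$. Bounding $Y$ by its absolute row sums gives
\[
Y\le C\sum_{|x-y|=1}(z_x-z_y)^2\,n_x\,F(n-\delta_x)^2 .
\]
Here $(z_x-z_y)^2\le C\ell^{-2}(1-z_x^2)$ unless $x=\ell$. It follows that
$\la Y\ra\le C\ell^{-2}(U'(0)+U(0))$.

The operator $F$ is a contraction into the subspace $n_0=0$. Let $\psi_j$ be
an orthonormal eigenbasis of $K$. Jensen's inequality, applied to each vector
$F\psi_j$ and then to the sum over $j$, yields
\[
Z'\ge\sum_j(F\psi_j,e^{-\beta K'}F\psi_j)\ge Z\,U(0)\,
e^{-\beta\la Y\ra/U(0)} .
\]
Since $\beta/\ell^2\le C\log^2\beta$, the lemma follows. \mybox

\medskip\noindent{\bf Proof of Theorem~\ref{local}.}
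Replacing $V$ by $V'$ changes $\log Z$ and $\log\Tr e^{-\beta(K-K_W/2)}$ by at
most $p\beta\|V-V'\|_1$. After this replacement, let $Z_1,Z_2$ be the partition
functions of the two components of $\Lambda\setminus W$, an empty component
counting as $1$. Removing the bonds leaving $W$ gives
$\Tr e^{-\beta(K-K_W/2)}\le Z_1Z_2\Tr_We^{-\beta K_W/2}$. Requiring $W$ and its
neighbours to be empty gives $Z\ge Z_1'Z_2'$. The two lemmas and the
Peierls--Bogoliubov inequality complete the proof. \mybox

\medskip
We record two ways of using such bounds. Let $\Pi_{xy}$ project onto total spin
$2S$ of the sites $x,y$. Then $1-\Pi_{xy}\le k_{xy}$, and the range of
$\Pi_{xy}$ consists of symmetric vectors. Consequently, if $Y$ acts on these
two sites and is odd under their exchange,
\begin{equation}
n_x\le2n_y+Ck_{xy},\qquad
|\la XY\ra|\le\|Y\|\bigl(2\|X\|\la k_{xy}\ra^{1/2}+\|[X,\Pi_{xy}]\|\bigr).
\label{odd}
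\end{equation}

\section{The free energy in zero field}

\begin{theo}\label{free}
For every $S$ there is $c>0$ such that, as $T\to0$,
\[
f(T,0)=-\frac{\zeta(3/2)}{\sqrt{4\pi S}}\,T^{3/2}+\frac{T^2}{4S^2}+O(T^{2+c}).
\]
\end{theo}

Let $M=\beta^\eta$ and $\mu=M/\beta$, where the small number $\eta>0$ is chosen
at the end. In the lemmas below $V$ is a wall at the origin:
\[
V(x)=\mu\quad(x<0),\qquad 0\le V(0)\le\mu,\qquad V(x)=0\quad(x>0).
\]
Both ends of $\Lambda$ are at distance at least $\beta$ from the origin. We
write $X\lesssim Y$, or $X=\tO(Y)$, if $|X|\le M^CY$ for large $\beta$. A site
or bond is \emph{near} if it lies within $M^C\sqrt\beta$ of the origin.
Statements about near sites hold for any fixed exponent in this definition.
None of the exponents depends on $\eta$.

We compare $\rho(x)=\la n_x\ra$ with the free density
$\rho_0(x)=(e^{\beta\Omega}-1)^{-1}(x,x)$. For a given site $x$ and
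$0\le t\le\beta$, put
\[
G_t=\sum_{j\ge0}P_{t+j\beta}\delta_x=P_t\delta_x+\phi_t .
\]
Thus $G_0-G_\beta=\delta_x$ and $G_\beta(x)=\rho_0(x)$.

\begin{lemm}\label{kernel}
For $0\le t\le\beta$, $\|P_t\delta_x\|_\infty\le C(1+t)^{-1/2}$ and
\[
\|\nabla P_t\delta_x\|_1+\|P_td_e\|_1\le\frac{C(1+\mu t)}{(1+t)^{1/2}},\qquad
\|\Delta P_t\delta_x\|_1+\|\nabla P_td_e\|_1\lesssim\frac1{1+t}.
\]
If $x$ is near, then $\|\phi_t\|_\infty+\|\nabla\phi_t\|_1\lesssim\theta$ and
$\|\Delta\phi_t\|_1\lesssim\theta^2$. Outside a near interval, $P_t\delta_x$
and $\nabla\phi_t$ have $\ell^1$ norm $O(\beta^{-100})$. Finally,
$\rho_0(0)\le C\theta M^{-1/2}$.
\end{lemm}

\noindent{\bf Proof.}
For $V=0$ the bounds on $P_t$ are the usual heat kernel bounds on
$\mathbb Z$, transferred to $\Lambda$ by reflection. In general
$0\le P_t\le e^{t\Delta}$ entrywise. This gives the supremum bound, and shows
that $P_t\delta_x$ has mass $O(e^{-cM})$ beyond distance $M\sqrt\beta$ from
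$x$. The bounds on $\nabla P_t\delta_x$, $P_td_e$ and $\Delta P_t\delta_x$
follow from $P_t=e^{t\Delta}-\int_0^te^{(t-s)\Delta}VP_s\,ds$ and its
transpose. For $\nabla P_td_e$ use $P_t=P_{t/2}P_{t/2}$.

Next, $\Omega\phi_t=\beta^{-1}\Theta(\beta\Omega)P_{t+\beta/2}\delta_x$ with
$\Theta(z)=ze^{z/2}/(e^z-1)$. The function $\Theta$ is analytic and decays
exponentially in the sector $|\arg(z+1)|\le\pi/4$. Put
$\omega(y)=c\theta|y-x|$. For small $c$, the numerical range of
$e^\omega\beta\Omega e^{-\omega}$ lies in this sector, at distance at least
$1/2$ from its boundary. By Cauchy's formula
$e^\omega\Theta(\beta\Omega)e^{-\omega}$ is uniformly bounded on $\ell^2$.
Since $\|e^\omega P_{t+\beta/2}\delta_x\|_2\le C\beta^{-1/4}$, we obtain
\begin{equation}
\|e^{\omega/2}\,\Omega\phi_t\|_1\le C\theta^2. \label{CT}
\end{equation}
The solution of $\Omega u=0$ satisfying the left boundary condition is a
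hyperbolic cosine on $y\le0$ and is linear on $y\ge0$. With the maximum
principle this gives
\begin{equation}
0\le\Omega^{-1}(y,z)\le C(\mu^{-1/2}+z_+)
\exp\bigl(-c\sqrt\mu\,(\min(z,0)-y)_+\bigr). \label{res}
\end{equation}
By~(\ref{CT}) and~(\ref{res}), $\|\phi_t\|_\infty\lesssim\theta$. They also
show that $\Delta\phi_t=V\phi_t-\Omega\phi_t$ has $\ell^1$ norm
$\tO(\theta^2)$ and decays exponentially, on the scale $\sqrt\beta$, outside a
near interval. Up to sign, $\nabla_e\phi_t$ is the sum of $\Delta\phi_t$ on
either side of $e$. This proves the statements about $\nabla\phi_t$. The last
bound follows from $\rho_0(0)\le(\beta\Omega)^{-1}(0,0)$. \mybox

\medskip
All correlation functions of finitely many local operators are bounded. So in
sums weighted by $P_t\delta_x$, $\nabla G_t$ or their gradients we may, and
shall, keep only the near terms.

\begin{lemm}\label{two}
For near sites $x,y$, near bonds $e$, and $0\le t\le\beta$,
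\[
\rho(x)\lesssim\theta,\qquad \la k_e\ra\lesssim\theta^2,\qquad
\la b_x(t)b_y^\dagger\ra\le P_t(x,y)+\tO(\theta).
\]
\end{lemm}

\noindent{\bf Proof.}
By Theorem~\ref{local}, $\la K_W\ra\lesssim\theta^2$ for a near interval $W$
containing the origin. This bounds $\la k_e\ra$. It also gives a site
$y\in[-\sqrt\beta,-1]$ with $\rho(y)\lesssim\theta$. Lemma~\ref{gap}
and~(\ref{odd}) extend this to all near sites. In particular
$\la b_y^\dagger b_x\ra\lesssim\theta$.

Fix $y$ and put $u_t(x)=\la b_x(t)b_y^\dagger\ra$. Theorem~\ref{wick} gives
$|\la J_e(s)b_y^\dagger\ra|\lesssim\theta\sum_{z\in e}u_s(z)$. Hence,
by~(\ref{duh}),
\[
u_t(x)\le P_t(x,y)+M^C\theta+M^C\theta\int_0^t\sum_e
|\nabla_eP_r\delta_x|\sum_{z\in e}u_{t-r}(z)\,dr .
\]
The integral is $\tO(1)$ if $u_{t-r}(z)$ is replaced by $P_{t-r}(z,y)$, and
$\tO(\sqrt t)$ if it is replaced by $1$. Take $t_0=\beta M^{-C'}$ with $C'$
large. Let $\nu(w)$ be the maximum of $(u_t(x)-P_t(x,y))_+$ over $|x|\le w$
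and $t\le t_0$. Then
\[
\nu(w)\le\tO(\theta)+\tfrac12\,\nu(w+2M\sqrt\beta).
\]
Iterating $\lfloor M\rfloor$ times, and using $\nu\le C$, proves the claim for
$t\le t_0$. The matrix $\la b_x(t)b_y^\dagger\ra$ is positive semidefinite,
and its diagonal entries are convex in $t$. They are $\tO(\theta)$ at $t_0$
and at $\beta$. This covers $t\ge t_0$. \mybox

\medskip
We call the factors in Theorem~\ref{wick} contractions. By Lemma~\ref{two}, a
contraction of near operators at time distance $t\le3\beta/4$ is
\begin{itemize}
\item $\tO(\theta)$, if the creation operator stands on the left;
\item at most $P_t(x,y)+\tO(\theta)\lesssim(1+t)^{-1/2}$, if it stands on the
right.
\end{itemize}
We apply these rules to $C_{ee'}(t)=\la J_e^\dagger(t)J_{e'}\ra$.

\begin{lemm}\label{JJ}
Let $e,e'$ be near and $0\le t\le\beta/2$. Put
$\Gamma_{ee'}(t)=\max_{y\in e,\,z\in e'}\la b_y^\dagger(t)b_z\ra$, so that
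$\Gamma_{ee'}(t)\lesssim\theta$. Then
\begin{align}
|C_{ee'}(t)|&\le\Gamma_{ee'}(t)^2\,q_t(e,e')+\tO\bigl(\theta^3/(1+t)\bigr),
\label{JJ1}\\
|C_{ee'}(\beta-t)|&\lesssim\theta^2q'_t(e,e')+\theta^3/(1+t). \label{JJ2}
\end{align}
Here $q_t,q_t'\ge0$ have row and column sums $\tO(1/(1+t))$, and
$q_t\le C(1+\mu t)^2(1+t)^{-3/2}$.
\end{lemm}

\noindent{\bf Proof.}
By~(\ref{duh}),
\[
\nabla_ea(s)=b(P_Rd_e)(s-R)+
\Bigl\{\nabla_e(a-b)(s)-g\int_0^RJ(P_rd_e)(s-r)\,dr\Bigr\}.
\]
The first term will be called linear; its weight is $\|P_Rd_e\|_1$. The term in
braces will be called cubic. By Lemma~\ref{kernel} it is dominated by a
superposition, of total weight $\tO(1)$, of monomials $b^\dagger bb$ at times
in $[s-R,s]$. The adjoint decomposition of $\nabla_ea^\dagger(s)$ involves
monomials $b^\dagger b^\dagger b$ at times in $[s,s+R]$.

For~(\ref{JJ1}), write
$C_{ee'}(t)=\la\pi_e^\dagger(t)\,\nabla_ea(t)\,\nabla_{e'}a^\dagger\,
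\pi_{e'}\ra$ and decompose both gradients with $R=t/3$. Suppose both terms are
linear. The pairings that contract them with each other are bounded by the
right side of~(\ref{JJ1}), with
\[
q_t(e,e')=C\,\bigl(|P_Rd_e|,\,P_R|P_Rd_{e'}|\bigr).
\]
This kernel has the stated properties by Lemma~\ref{kernel}. The other
pairings have three contractions of the first kind, and total weight
$\tO(1/(1+t))$.

Suppose the right term is cubic. The last three annihilation operators have no
creation operator on their right, and so contribute $\tO(\theta^3)$. The left
term contributes its weight and one further contraction if it is linear, and
two further contractions if it is cubic. Each of these factors is
$\tO((1+t)^{-1/2})$. The case of a cubic left term follows by taking adjoints.

For~(\ref{JJ2}), write
$C_{ee'}(\beta-t)=\la\nabla_{e'}a^\dagger(t)\,\pi_{e'}(t)\,\pi_e^\dagger\,
\nabla_ea\ra$ and take $R=\beta/8$. We assign each contraction to its
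annihilation operator. The right gradient contributes $\tO(\theta^2)$, from a
weight and one contraction or from two contractions. The left gradient
contributes $\tO((1+t)^{-1/2})$, from a weight or from one contraction. At
most one operator of $\pi_{e'}$ is paired with the right gradient. Therefore
$\pi_{e'}$ contributes
\[
\lesssim(1+t)^{-1/2}\Bigl(\theta+\sum_{y\in e,\,z\in e'}P_t(y,z)\Bigr).
\]
This proves~(\ref{JJ2}) with $q'_t(e,e')=(1+t)^{-1}\sum P_t(y,z)$. \mybox

\begin{lemm}\label{dens}
Let $\mathcal E=\frac g4\sum_e(\nabla_e\rho_0)^2$. Then
\[
\Bigl|\rho(0)-\rho_0(0)-\frac{\partial\mathcal E}{\partial V(0)}\Bigr|
\le C\rho_0(0)^2+\tO(\theta^{5/2}).
\]
\end{lemm}

\noindent{\bf Proof.}
Fix a near site $x$, and write $[t]$ for $t$ modulo $\beta$. For any operator
$X$ and $0\le r\le\beta$,
\begin{equation}
\la b_x^\dagger(r)X\ra=\la[X,b^\dagger(G_{\beta-r})]\ra
-g\int_0^\beta\la J^\dagger(G_s)([r+s])\,X\ra\,ds . \label{SD}
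\end{equation}
Indeed, the function $s\mapsto\la b^\dagger(G_s)([r+s])X\ra$ has $g$ times the
integrand as its derivative. It jumps by minus the commutator term at
$s=\beta-r$, and $G_0-G_\beta=\delta_x$.

Use~(\ref{SD}) first with $X=b_x$ and $r=0$. Since all matrices are real,
$\la J^\dagger(G_r)(r)b_x\ra=\la b_x^\dagger(r)J(G_r)\ra$. A second use
of~(\ref{SD}) then gives
\begin{align}
\la b_x^\dagger b_x\ra&=(1-g\rho(x))\rho_0(x)
-g\int_0^\beta\la[J(G_r),b^\dagger(G_{\beta-r})]\ra\,dr+I_x, \label{exact}\\
I_x&=g^2\int_0^\beta\!\!\int_0^\beta\sum_{e,e'}
\nabla_eG_s\,\nabla_{e'}G_r\,C_{ee'}([r+s])\,dr\,ds. \nonumber
\end{align}
By Lemma~\ref{kernel},
\begin{equation}
\|G_r\|_\infty+\|\nabla G_r\|_1\lesssim(1+r)^{-1/2},\qquad
\|\nabla G_r\|_\infty\le\|\Delta G_r\|_1\lesssim(1+r)^{-1}. \label{Gb}
\end{equation}

For $e=(y,z)$, the relations~(\ref{triple}) give
\[
\la[J_e,b^\dagger(\varphi)]\ra=\tfrac12(\varphi(y)+\varphi(z))\nabla_e\rho
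+\tfrac12\la gn_yn_z-k_e\ra\nabla_e\varphi .
\]
The last expectation is $\tO(\theta^2)$, so its contribution to~(\ref{exact})
is $\tO(\theta^3)$. Put
\[
\kappa_x(y)=\int_0^\beta G_r(y)G_{\beta-r}(y)\,dr
=-\frac{\partial\rho_0(y)}{\partial V(x)} .
\]
The second equality is Duhamel's formula for $\sum_{j\ge1}P_{j\beta}$.
Theorem~\ref{wick} shows that
$|\rho(x)-\la b_x^\dagger b_x\ra|\le C\rho(x)^2$. Hence~(\ref{exact}) becomes
\begin{equation}
\Bigl|\rho(x)-\rho_0(x)+\frac g2\sum_e\nabla_e\rho\,\nabla_e\kappa_x\Bigr|
\le C\rho(x)^2+C\rho_0(x)^2+|I_x|+\tO(\theta^3). \label{main}
\end{equation}
The product rule and~(\ref{Gb}) give $\|\Delta\kappa_x\|_1\lesssim\theta$.

Now insert Lemma~\ref{JJ} in $I_x$. Uniformly in $t$,
\begin{equation}
\int_0^\beta\|\nabla G_r\|_1\|\nabla G_{[t-r]}\|_1\,dr\lesssim1. \label{conv}
\end{equation}
So the terms $\theta^3/(1+t)$ contribute $\tO(\theta^3)$. If $r+s>\beta/2$,
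one of the two gradients in $I_x$ is uniformly $\tO(\theta^2)$. By the row and
column sums of $q_t$ and $q_t'$, this region contributes
\[
\lesssim\theta^4\int_0^\beta\|\nabla G_r\|_1\,dr\int_0^\beta\frac{dt}{1+t}
\lesssim\theta^3 .
\]
There remains the term $\Gamma^2q_t$ with $t=r+s\le\beta/2$.
By~(\ref{conv}) and the pointwise bound on $q_t$, it contributes
$\tO(\theta^2)$. Its part with $t\ge\sqrt\beta$ contributes only
$\tO(\theta^{5/2})$. Summation by parts in~(\ref{main}) now gives
\begin{equation}
\rho(x)=\rho_0(x)+\tO(\theta^2)\qquad\hbox{for all near }x. \label{crude}
\end{equation}

Finally take $x=0$. By~(\ref{crude}), replacing $\rho$ by $\rho_0$ in the sum
in~(\ref{main}) costs $\tO(\theta^3)$. The sum term then equals
$-\partial\mathcal E/\partial V(0)$. It remains to improve the bound for
$\Gamma^2q_t$ when $t=r+s\le\sqrt\beta$. There we may replace $G_r$ by
$P_r\delta_0$, and likewise $G_s$, with an error $\tO(\theta^3)$. We may then
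keep only bonds within distance $\beta^{1/3}$ of the origin. For sites $y$ of
these bonds, $\rho(y)=\rho_0(0)+\tO(\theta^{4/3})$, by~(\ref{crude}) and
$|\nabla\rho_0|\lesssim\theta^2$. Logarithmic convexity in $t$ gives
\[
\la b_y^\dagger(t)b_y\ra\le C\rho(y)^{1-t/\beta}\le C(\rho(y)+\theta^2).
\]
Thus $\Gamma_{ee'}(t)\le C\rho_0(0)+\tO(\theta^{4/3})$. In this range
$\mu t\le1$, so the bounds on $q_t$ and on $\|\nabla P_r\delta_0\|_1$ contain
no power of $M$. The contribution is therefore at most
$C\rho_0(0)^2+\tO(\theta^{8/3})$. \mybox

\medskip\noindent{\bf Proof of Theorem~\ref{free}.}
On $\Lambda=\{1,\dots,L\}$ take $V(x)=\mu\min(1,(\xi+1-x)_+)$, where $\xi$ is
real. As $\xi$ grows, the potential changes at the single site
$x=\lceil\xi\rceil$, which plays the role of the origin. Put
$Z_0=\det(1-e^{-\beta\Omega})^{-1}$. Then $\partial_\xi\log Z=-M\rho(x)$ and
$\partial_\xi\log Z_0=-M\rho_0(x)$. By Lemma~\ref{dens} and the last bound of
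Lemma~\ref{kernel},
\begin{equation}
\bigl|\partial_\xi(\log Z-\log Z_0+\beta\mathcal E)\bigr|
\le C\theta M^{-1/2}\,|\partial_\xi\log Z_0|+M^C\theta^{5/2}. \label{sweep}
\end{equation}
We integrate from $\xi=2\beta$ to $\xi=L-2\beta$, divide by $L$, and let
$L\to\infty$.

At the second endpoint, the limits of $L^{-1}\log Z$ and $L^{-1}\log Z_0$ are
$O(e^{-M})$. At the first, $L^{-1}\log Z\to-f(T,0)/T$. There $\Omega$ differs
from $-\Delta$ by an operator of fixed rank, and $\Omega\ge cL^{-2}$ for large
$L$. So by interlacing of eigenvalues
\[
\frac1L\log Z_0\to-\int_{-\pi}^\pi\log\bigl(1-e^{-2\beta(1-\cos k)}\bigr)
\frac{dk}{2\pi}=\frac{\zeta(3/2)}{\sqrt{4\pi\beta}}+O(\theta^3).
\]

To evaluate $\mathcal E$, write
$\rho_0(x)=(\beta\Omega)^{-1}(x,x)+w(\Omega)(x,x)$, with $w$ continuous on
$[0,4+\mu]$. Approximating $w$ by polynomials shows that the second term tends
to a constant, on either side of the wall, as $x$ recedes from the wall and
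from the ends. To the left of the wall the same is true of the first term. To
the right of it, $\Omega^{-1}(x+1,x+1)-\Omega^{-1}(x,x)=1$. Hence
$\mathcal E/L$ tends to $g/(4\beta^2)$ at the first endpoint, and to $0$ at
the second.

Since $\log Z_0$ is monotone in $\xi$, we obtain from~(\ref{sweep})
\[
-\frac{f(T,0)}T=\frac{\zeta(3/2)}{\sqrt{4\pi\beta}}-\frac g{4\beta}
+O\bigl(\theta^2M^{-1/2}+M^C\theta^{5/2}\bigr).
\]
Choose $\eta$ so small that $M^C\le\beta^{1/8}$, and substitute $\beta=S/T$.
\mybox

\section{Magnetization, correlations and susceptibility}

Let $\mathcal L$ be the Laplace--Beltrami operator on the unit sphere
$|\bn|=1$. For $u\ge0$, let $E(u)$ be the lowest eigenvalue of
$-\frac12\mathcal L+u(1-n^3)$. Let $\bn(t)$ be the stationary diffusion with
generator $\frac12\mathcal L$, and put $\bs_x=\bS_x/S$. By a theorem of
Araki~\cite{Araki}, $f$ is analytic in $h$, and the finite chain Gibbs states
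converge to a translation invariant state. In zero field we denote this state
by $\la\cdot\ra_\infty$.

\begin{theo}\label{scaling}
For every $S$, the following hold as $T\to0$.\\
(a) If $h=uT^2/S^3$ with $u>0$ fixed, then
\[
f(T,h)-f(T,0)=\frac{T^2}{S^2}\,\bigl(E(u)+o(1)\bigr),
\]
and the magnetization $S-\partial_hf$ tends to $S(1-E'(u))$.\\
(b) If $x_jT/S^2\to t_j$ with $t_1<\dots<t_k$, then
\[
\la\sigma_{x_1}^{i_1}\cdots\sigma_{x_k}^{i_k}\ra_\infty\to
\mathbb E\bigl[n^{i_1}(t_1)\cdots n^{i_k}(t_k)\bigr].
\]
In particular, $\la\bS_0\cdot\bS_x\ra_\infty\to S^2e^{-|t|}$ if
$xT/S^2\to t\ne0$.\\
(c) The susceptibility $\chi(T)=T^{-1}\sum_x\la S_0^3S_x^3\ra_\infty$ satisfies
$T^2\chi(T)\to2S^4/3$.
\end{theo}

Write $\dot X=i[K,X]$ and $D(X)=\la[X,[K,X]]\ra$. The first lemma is of the
type introduced by Falk and Bruch~\cite{FB}.

\begin{lemm}\label{KMS}
For Hermitian $X$ and $Y$,
\begin{align}
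\bigl|{\rm Re}\la X\dot Y\ra-\beta^{-1}\la i[X,Y]\ra\bigr|
&\le\tfrac12\sqrt{D(X)D(Y)}, \label{K1}\\
\Bigl|{\rm Re}\la XY\ra-\beta^{-1}\!\int_0^\beta\la X(t)Y\ra\,dt\Bigr|
&\le\|Y\|\sqrt{\beta D(X)}. \label{K2}
\end{align}
\end{lemm}

\noindent{\bf Proof.}
Let $\lambda_j$ be the eigenvalues of $K$, let $w_j$ be their Gibbs weights,
and put $v=\beta(\lambda_k-\lambda_j)/2$. Then
$\beta D(X)=2\sum_{j,k}(w_j+w_k)\,v\tanh v\,|X_{jk}|^2$. The two differences
are the sums of $(w_j+w_k)X_{jk}Y_{kj}$ multiplied by $i(v-\tanh v)/\beta$ and
by $\frac12(1-v^{-1}\tanh v)$, respectively. Both $|v-\tanh v|$ and
$(1-v^{-1}\tanh v)^2$ are at most $v\tanh v$. Apply the Cauchy--Schwarz
inequality. \mybox

\medskip
From now on either $V=0$, or $V=uT^2/S^4$ on $x<x_0$ and $V=0$ on $x\ge x_0$.
In the second case we consider only intervals within distance $O(\beta)$ to
the right of $x_0$. The symbols $\lesssim$ and $\tO$ now hide a power of
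$\log\beta$. In both cases Theorem~\ref{local} gives
\begin{equation}
\la K_W\ra\lesssim\beta^{-1}+|W|\beta^{-3/2}. \label{KW}
\end{equation}

Put $\ell=\lfloor\beta^{7/10}\rfloor$. A \emph{block spin} is an average
$\bm=\sum w(x)\bs_x$ over $\ell$ consecutive sites. Here $w$ is a tent function
of sum $1$ that vanishes at the two end sites. Thus $w\le C/\ell$ and
$|\nabla w|\le C/\ell^2$. Polynomials in averaged spins are real, independent
of $\beta$, and symmetrically ordered. By Lemma~\ref{gap} and~(\ref{KW}),
$\la k_{xy}\ra\lesssim\beta^{-1/10}$ if $|x-y|\le2\ell$. Hence,
by~(\ref{odd}),
\begin{equation}
\la|\bm|^2\ra=1+o(1),\qquad \la X(\bs_x-\bm)\ra=o(1). \label{repl}
\end{equation}
Here $x$ lies in or next to the block, and $X$ is a polynomial in block spins
and in spins at distance more than $2\ell$ from $x$.

\begin{lemm}\label{parts}
Let $I=[x_1,x_2]$, with $x_1<x_2$, and suppose that $\delta=|I|T/S^2$ is
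bounded. Let $\bar\bs$ be the mean of $\bs_x$ over $I$, and let $\bm_-,\bm_+$
be the block spins adjoining $I$ on the left and on the right. Let $\bX$ be a
vector of polynomials in $\bm_+$, $\bm_-$ and block spins further to the left.
With $\partial_j=\partial/\partial m_+^j$ and summation over repeated indices,
\[
\la\bX\cdot(\bs_{x_2}-\bs_{x_1})\ra=\delta\,\bigl\la
(\bar\bs\cdot\bm_+)\,\partial_jX^j-\bar\sigma^jm_+^i\,\partial_jX^i
-\bar\bs\cdot\bX\bigr\ra+\tO(\beta^{-1/20}).
\]
\end{lemm}

\noindent{\bf Proof.}
We first show that a polynomial $X$ in block spins satisfies
\begin{equation}
D(X)\lesssim\ell^{-3}. \label{DX}
\end{equation}
Only $O(\ell)$ bonds contribute. For such a bond $e$, let $X_e$ be obtained
from $X$ by replacing the two values of each $w$ on $e$ by their mean. Then
$[k_e,X_e]=0$. The difference $X'=X-X_e$ obeys $\|X'\|\le C\ell^{-2}$ and
$\|[X_e,X']\|\le C\ell^{-3}$. Now
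\[
[X,[k_e,X]]=[X',[k_e,X']]+[k_e,[X_e,X']],
\]
and the expectation of this is at most
$C\ell^{-4}+C\ell^{-3}\la k_e\ra^{1/2}$. By~(\ref{KW}),
$\sum_e\la k_e\ra^{1/2}\lesssim\ell\beta^{-3/4}\le1$, which proves~(\ref{DX}).

For $e=(x,x+1)$ put $\bj_e=g\,\bS_x\times\bS_{x+1}$. Then
$i[k_e,\bS_x]=\bj_e=-i[k_e,\bS_{x+1}]$. The operator $\nabla_e\bS$ connects the
multiplet of spin $2S$, where $k_e=0$, only with that of spin $2S-1$, where
$k_e=2$. Hence
\[
i[k_e,\bj_e]=-\tfrac12[k_e,[k_e,\nabla_e\bS]]=-2\nabla_e\bS+{\mathbf r}_e,
\qquad \Pi_e{\mathbf r}_e={\mathbf r}_e\Pi_e=0 .
\]
Consider ${\mathbf Q}=\sum_{x_1\le x<y\le x_2}\bS_x\times\bS_y$. For a bond $e$
inside $I$, the operator ${\mathbf Q}-S\bj_e$ commutes with $k_e$. Let
$\bj_-,\bj_+$ belong to the two bonds leaving $I$, and write
$\bS_A=\sum_{x\in A}\bS_x$. Then
\begin{equation}
\dot{\mathbf Q}=2S(\bS_{x_2}-\bS_{x_1})
+\bS_{I\setminus x_1}\times\bj_-+\bS_{I\setminus x_2}\times\bj_+
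+S\sum_{e\subset I}{\mathbf r}_e . \label{Qdot}
\end{equation}
We take the scalar product with $\bX$, and then the real part of the
expectation.

Estimating commutators in norm gives $D(Q^i)\le C|I|^2$. Also $\bX$ commutes
with ${\mathbf Q}$. So by~(\ref{K1}) and~(\ref{DX}) the left side contributes
$\tO(\beta\ell^{-3/2})=\tO(\beta^{-1/20})$. The last sum contributes at most
$C\la K_I\ra\lesssim\beta^{-1/2}$.

In the two boundary terms we replace the spin sums by
$\bS(\varphi)=\sum_{x\in I}\varphi(x)\bS_x$, where
$\varphi(x)=\min(1,\beta^{-1/3}\,{\rm dist}(x,\{x_1,x_2\}))$. Since $\bj_\pm$
is odd under exchange, (\ref{odd}) and~(\ref{KW}) bound the error by
$\tO(\beta^{1/3-1/2})$. These terms then become
$\la{\mathbf Y}\cdot\bj_\pm\ra$, with ${\mathbf Y}=\bX\times\bS(\varphi)$.

Let ${\mathbf R}_\pm$ be the total spin to the right of the bond of $\bj_\pm$.
As $V=0$ there, $\dot{\mathbf R}_\pm=-\bj_\pm$ and $D(R_\pm^i)\le C$. The
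factors $\bX$ and $\bS(\varphi)$ involve disjoint sets of bonds. Therefore the
proof of~(\ref{DX}) gives
$D(Y^i)\lesssim\beta^2\ell^{-3}+\sum_e(\nabla_e\varphi)^2
\lesssim\beta^{-1/10}$. Applying~(\ref{K1}) once more, we find
\[
2S^2\la\bX\cdot(\bs_{x_2}-\bs_{x_1})\ra
=\beta^{-1}\la i[Y^j,R_-^j+R_+^j]\ra+\tO(\beta^{-1/20}).
\]
Both ${\mathbf R}_-$ and ${\mathbf R}_+$ rotate $\bm_+$, according to
$i[m_+^k,R^j]=\epsilon_{jkl}m_+^l$. Each of them thereby contributes
$(\bS(\varphi)\cdot\bm_+)\partial_jX^j-S^j(\varphi)m_+^i\partial_jX^i$. In
addition ${\mathbf R}_-$ rotates $\bS(\varphi)$, which contributes
$-2\bS(\varphi)\cdot\bX$. Since
$\bS(\varphi)=S|I|\bar\bs+O(\beta^{1/3})$, the lemma follows. \mybox

\medskip\noindent{\bf Proof of Theorem~\ref{scaling}.}
Let $\beta\to\infty$ with $|I|T/S^2\to\delta\in(0,1)$. The averaged spins are
bounded, and their commutators tend to zero in norm. So along subsequences
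their joint moments converge to those of a probability measure on a product of
unit balls. By~(\ref{repl}), block spins become unit vectors. This holds for
any sequence of chains and positions, so the terms $o(1)$ below are uniform.

Apply Lemma~\ref{parts} with $\bX=\bm_-$ to the intervals $[x_1,x]\subset I$.
It gives $\la\bm_-\cdot\bs_x\ra\ge1-C\delta-o(1)$. Thus
\begin{equation}
\la|\bar\bs-\bm_-|^2\ra+\la|\bm_+-\bm_-|^2\ra\le C\delta+o(1). \label{cont}
\end{equation}
Let $F$ be a polynomial on $\mathbb R^3$, and $U$ a polynomial in $\bm_-$ and
block spins further to the left. Take
$\bX=U\int_0^1\nabla F(\bm_-+s(\bm_+-\bm_-))\,ds$. When $\bar\bs=\bm_+=\bm_-$
is a unit vector, the polynomial on the right side of Lemma~\ref{parts} equals
$\frac12U\mathcal LF(\bm_-)$. By~(\ref{repl}) and~(\ref{cont}) we conclude that
\begin{equation}
\la UF(\bm_+)\ra=\la U\,(F+\tfrac\delta2\mathcal LF)(\bm_-)\ra
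+O(\delta^{3/2})+o(1). \label{ito}
\end{equation}

(a) Put $N=\lfloor\delta S^2/T\rfloor$. Let $K_j$ have the field on $x<jN$
only, with partition function $Z_j$ and Gibbs state $\la\cdot\ra_j$. Let
$\bm_j$ be the block spin starting at $jN$. The rotor has a smooth positive
ground state. So for every $\epsilon>0$ there is a polynomial $F\ge1$ on the
sphere with
\[
\bigl|\bigl(\tfrac12\mathcal L-u(1-n^3)+E(u)\bigr)F\bigr|\le\epsilon .
\]
Put $\Psi_j=\Tr e^{-\beta K_j}F(\bm_j)$, which is comparable to $Z_j$. If $I$
is the interval between the blocks $j$ and $j+1$, then
$\beta(K_{j+1}-K_j)=u\delta(1-\bar\sigma^3)+o(1)$ in norm. Expand to first
order in this perturbation. Using~(\ref{K2}), (\ref{DX}), (\ref{cont})
and~(\ref{ito}), we get
\begin{align*}
\Psi_{j+1}/Z_j&=\bigl\la F(\bm_{j+1})\,(1-u\delta(1-\bar\sigma^3))\bigr\ra_j
+O(\delta^2)+o(1)\\
&=\la F(\bm_j)\ra_j\,
\bigl(1-\delta E(u)+O(\epsilon\delta)+O(\delta^{3/2})+o(1)\bigr).
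\end{align*}
The constant in $O(\epsilon\delta)$ does not depend on $F$. Multiply the ratios
$\Psi_{j+1}/\Psi_j$ along the chain and let $L\to\infty$. This gives
\[
\frac{S^2}{T^2}\bigl(f(T,h)-f(T,0)\bigr)
=E(u)+O(\epsilon)+O(\delta^{1/2})+o(1).
\]
Let $T$, $\delta$ and $\epsilon$ tend to zero, in this order. The left side is
concave in $u$ and $E$ is differentiable, so the derivatives converge too.

(b) By~(\ref{repl}) we may replace each spin by a block spin $\bm(t_j)$ at the
same place. Let $F$ be a harmonic polynomial, homogeneous of degree $l$, and
let $U$ be a polynomial in $\bm(t_1),\dots,\bm(t_{k-1})$. Divide
$[t_{k-1},t_k]$ into steps of length $\delta$, iterate~(\ref{ito}), and let
$\delta\to0$ after $T\to0$. We obtain
\[
\la UF(\bm(t_k))\ra_\infty
=e^{-l(l+1)(t_k-t_{k-1})/2}\,\la UF(\bm(t_{k-1}))\ra_\infty+o(1).
\]
On the sphere every polynomial is a sum of such $F$. By rotation invariance, a
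single block spin is uniformly distributed in the limit. Induction on $k$
completes the proof.

(c) We use the complex rotation of McBryan and Spencer, in the form given by
Koma and Tasaki~\cite{KT}. Conjugate by $\exp\sum_y\varphi(y)n_y$, where
$\varphi$ has slope $\pm\alpha$ between $0$ and $x$ and is constant on either
side. This multiplies $b_0^\dagger b_x$ by $e^{-\alpha|x|}$. It changes the
Hermitian part of $K$ by at most $C\alpha^2|x|$ in norm. Since the trace norm
of $e^X$ is at most $\Tr e^{(X+X^\dagger)/2}$, the choice $\alpha=c/\beta$
gives $|\la\bS_0\cdot\bS_x\ra_\infty|\le Ce^{-cT|x|}$. By~(b) and dominated
convergence,
\[
T^2\chi(T)=\frac T3\sum_x\la\bS_0\cdot\bS_x\ra_\infty\to
\frac{S^4}3\int_{-\infty}^\infty e^{-|t|}\,dt=\frac{2S^4}3 .
\]
\mybox

\section{Conclusions}

We have determined the free energy of the ferromagnetic chain through order
$T^2$, for every spin. By Theorems~\ref{free} and~\ref{scaling}, when
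$S^3h/T^2$ is held fixed,
\[
f(T,h)=-\frac{\zeta(3/2)}{\sqrt{4\pi S}}\,T^{3/2}
+\frac{T^2}{S^2}\Bigl(\frac14+E\Bigl(\frac{S^3h}{T^2}\Bigr)\Bigr)+o(T^2).
\]
The constant $1/4$ and the function $E$ were obtained by different arguments,
and this permits a check. For large $u$ the rotor has
$E(u)=\sqrt u-\frac14+o(1)$. The constants cancel, leaving the free magnon term
$T\sqrt{h/S}$, as one expects for a polarized chain. For $S=1/2$ our results
read $f(T,0)=-1.042\ldots T^{3/2}+T^2+o(T^2)$ and $\chi\sim1/(24T^2)$.

Let us separate what is new from what is borrowed. The formulas were predicted
in~\cite{Tak,TY,NT,TNS}, and the leading term of $f$ was proved in~\cite{NS}.
To our knowledge, the second term in Theorem~\ref{free} and all parts of
Theorem~\ref{scaling} are proved here for the first time. The terminology of Jacobson
generators follows~\cite{PSV}, while the realization for $sl(2)$ is
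Dyson's~\cite{Dyson}. Newman~\cite{Newman} showed that the Lee--Yang property
implies Gaussian bounds on moments. Theorem~\ref{wick} carries this idea over
to creation and annihilation operators at different times, using a rescaling
like that of Gurvits~\cite{Gurvits}. Measuring a pressure by the density at a
wall is the classical contact theorem. The operator ${\mathbf Q}$ is the
lattice form of the nonlocal charge of L\"uscher and Pohlmeyer~\cite{LP}, and
for $S=1/2$ it is a generator of the Yangian~\cite{Bernard}. We do not need
integrability, because the terms ${\mathbf r}_e$ in~(\ref{Qdot}) are controlled
by the energy. The main new steps are the uniform bound of
Theorem~\ref{local}, the expansion at the wall in Lemma~\ref{dens}, and the
integration by parts formula of Lemma~\ref{parts}.

Some questions remain open. The exponent $c$ in Theorem~\ref{free} is small,
whereas the next term is predicted to be of order $T^{5/2}$. We have not
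obtained the corrections to $\chi$ given in~\cite{Tak}. Finally, we identify
the correlation length $S^2/T$ in the scaling limit only. The rate of decay as
$|x|\to\infty$ at fixed $T$ is not determined here.

\end{document}
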